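\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathcal C}
\newcommand{\G}{\mathcal G}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cm}{c_{\mathrm m}}
\newcommand{\cd}{c_{\mathrm d}}
\newcommand{\cw}{c_{\mathrm w}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{The continuum limit of critical percolation on expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study bond percolation on a graph with $n$ vertices, largest adjacency eigenvalue $d$ and relative spectral gap $\gamma$, whose Perron vector has comparable entries; every regular graph has this last property. We prove that if $d\gamma^3$ exceeds a constant and $n\gamma^3\to\infty$, then the rescaled critical clusters converge, as measured metric spaces, to the continuum limit of the critical Erd\H{o}s--R\'enyi graph. Nothing is assumed about symmetry or short cycles, and the degrees may be bounded. The condition on $d\gamma^3$ is optimal up to the value of the constant.
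\end{abstract}

\section{Introduction}

\subsection*{Random graphs and their continuum limit}

Let $p=1/n+\lambda n^{-4/3}$. Aldous \cite{Al} showed that the component sizes of $G(n,p)$, multiplied by $n^{-2/3}$, converge to the lengths $Z_1>Z_2>\cdots>0$ of the excursions of $W(t)+\lambda t-t^2/2$ above its running minimum, where $W$ is a Brownian motion. Addario-Berry, Broutin and Goldschmidt \cite{ABG} proved that the components themselves, with distances multiplied by $n^{-1/3}$, converge to a sequence $\mathbf M^\lambda=(M_1,M_2,\dots)$ of compact metric spaces. The space $M_i$ is the real tree coded by twice the $i$-th excursion, with finitely many pairs of points glued according to a Poisson process under that excursion. It carries a measure of full support and total mass $Z_i$. With $d_{\rm GHP}$ the Gromov--Hausdorff--Prokhorov distance, put
\[
d_q(\mathbf A,\mathbf B)=\Big(\sum_{i\ge1}d_{\rm GHP}(A_i,B_i)^q\Big)^{1/q}.
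\]
The main theorem of \cite{ABG}, with the measures added in \cite{ABGM}, is convergence for $d_4$.

\subsection*{Percolation on expanders}

That theorem concerns percolation on the complete graph. We show that the complete graph can be replaced by any sufficiently good expander.

Let $\G_n$ be a connected graph on $n$ vertices, where $n$ ranges over an infinite set. Let $d>d_2$ be its two largest adjacency eigenvalues, and let $\gamma=\min(1,1-d_2/d)$. The \emph{principal ratio} of $\G_n$ is the ratio of the largest to the smallest entry of its Perron vector. For a regular graph the principal ratio is $1$ and $d$ is the degree. Keep each edge independently with probability $p$, and let $\C_1,\C_2,\dots$ be the clusters in decreasing order of size.

\begin{thm}\label{main}
For every $\rho\ge1$ there is $C_0$ with the following property. Suppose that $\G_n$ has principal ratio at most $\rho$, and that
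\begin{equation}\label{hyp}
d\gamma^3\ge C_0,\qquad n\gamma^3\to\infty .
\end{equation}
Then there are a sequence $p_c$ and sequences $\cm,\cd,\cw$, the last three bounded away from $0$ and $\infty$, such that the following holds. Let $\lambda_n\to\lambda\in\mathbb R$ and $p=p_c(1+\cw\lambda_nn^{-1/3})$. Let $M_i^n$ be $\C_i$ with its graph distance multiplied by $\cd n^{-1/3}$ and its counting measure multiplied by $\cm n^{-2/3}$. Then
\[
(M_1^n,M_2^n,\dots)\xrightarrow{\ d\ }\mathbf M^\lambda
\]
for $d_q$, for every $q>3$, jointly with convergence of the masses in $\ell^2$.
\end{thm}

The second condition in \eqref{hyp} follows from the first when $d=o(n)$. The theorem applies, for instance, to every sequence of $d$-regular graphs with $d_2\le d/2$ once $d$ is a large enough constant. In that case short cycles may affect $p_c$ and the three constants, but they do not affect the limit. Their effect on the constants disappears as $d\gamma^3$ grows.

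\begin{thm}\label{explicit}
If $\G_n$ is regular and $d\gamma^3\to\infty$, one may take $\cm=\cd=\cw=1$. If also $d\gamma^2/n^{1/3}\to\infty$, one may take $p_c=1/d$.
\end{thm}

The theorem of \cite{ABG} is the case $\G_n=K_n$, $q=4$, each cluster being rooted at a uniform vertex. It is natural to ask whether Theorem \ref{main} holds for all regular expanders. It does not: the exponent $3$ cannot be lowered, and $C_0$ cannot be taken arbitrarily small.

\begin{thm}\label{sharp}
There is $c>0$ such that, for every large enough $d$, there is a sequence of $d$-regular graphs with $d\gamma^3\ge c$ on which, for every sequence $p=p(n)$, we have $\P(|\C_2|\le n^{3/5})\to1$.
\end{thm}

\subsection*{The diameter}

Since $|\diam A-\diam B|\le2d_{\rm GHP}(A,B)$, Theorem \ref{main} also extends the limit law of \cite{ABG} for the diameter.

\begin{cor}
In the setting of Theorem \ref{main}, $\cd n^{-1/3}\max_i\diam\C_i$ converges in distribution to $\sup_i\diam M_i$.
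\end{cor}

\subsection*{Earlier work}

For transitive graphs, the width of the critical window and the order of the largest cluster were found under a triangle condition in \cite{BCHSS}, and under random walk conditions in \cite{Na,HN}. The closest result to ours is that of Blanc-Renaudie, Broutin and Nachmias \cite{BBN}. They obtain the limit $\mathbf M^\lambda$ for transitive graphs of diverging degree that satisfy conditions on the non-backtracking walk. These include the hypercube and high-degree expanders of logarithmic girth. Blanc-Renaudie and Nachmias \cite{BN} obtain the limit of the cluster sizes on high-dimensional tori. The metric limit is also known for weighted graphs converging to a graphon \cite{BBBSW} and for some long-range models \cite{CMS}.

For general sparse expanders, the results we know on Bernoulli percolation concern the giant component and its threshold \cite{ABS,FKM,CMW}. A critical window on all bounded-degree expanders is established in \cite{GP} for a different model, the level sets of the metric graph free field.

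Our strategy follows \cite{BBSW,BBN}. We stop just below the window, and compare the subsequent merging of clusters with a multiplicative random graph. The limit of that graph is supplied by Bhamidi, Broutin, Sen and Wang \cite{BBSW}, whose result we quote as Theorem \ref{bbsw}. Two new difficulties arise. Without transitivity, the mean cluster size depends on the starting vertex, and we can control it only in $L^q$. With bounded degree, the interaction between neighbouring clusters is not negligible, so their merging rate cannot be read off from diagrammatic bounds. We show that the rate is nevertheless asymptotically proportional to the product of the sizes, because the matrix of rates has an isolated top eigenvalue, which comes to dominate as clusters merge.

\subsection*{Plan of the paper}

Section \ref{s:two} estimates the two-point function, and Section \ref{s:vol} deduces bounds on volumes and distances. Section \ref{s:merge} identifies the merging rates. Theorems \ref{main} and \ref{explicit} are proved in Section \ref{s:limit}, and Theorem \ref{sharp} in Section \ref{s:sharp}.

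\section{The two-point function}\label{s:two}

\subsection{Notation and standard inequalities}

Until Section \ref{s:sharp} we assume the hypotheses of Theorem \ref{main}, and $n$ is large. Let $V$ be the vertex set and $D$ the adjacency matrix divided by $d$. The multigraph $\omega_\beta$ has a Poisson number of edges, of mean $\beta D(x,y)$, between $x$ and $y$, independently over pairs. This is percolation with $p=1-e^{-\beta/d}$. We couple the $\omega_\beta$ so that they increase with independent increments, and call the edges of an increment \emph{sprinkled}. We write $\C(x)$ for the cluster of $x$, and $\dist$ for the distance in $\omega_\beta$.

Let $\ip{f,g}=n^{-1}\sum_xf(x)g(x)$, and let $\psi>0$ satisfy $D\psi=\psi$ and $\ip{\psi,\psi}=1$. Then $1/\rho\le\psi\le\rho$, the row sums of $D$ are at most $\rho$, and $D^2(x,x)\le\rho/d$. The norms $\|f\|_q=\ip{\psi^2,|f/\psi|^q}^{1/q}$ are equivalent to the $L^q$ norms of the uniform measure, with equality for $q=2$, and $D$ contracts each of them. We shall often truncate: if $w\ge0$, $\|w\|_4\le\nu$ and $w^>=w\mathbf 1_{\{w>R\nu\}}$, then
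\begin{equation}\label{trunc}
w\le R\nu+w^>,\qquad \|w^>\|_2\le C\nu/R .
\end{equation}

For matrices, $\|\cdot\|$ is the operator norm on $\ell^2$, $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm, and inequalities are entrywise. The all-one matrix is $J$. For sets $A,B$ we write $f(A)=\sum_{x\in A}f(x)$ and $N(A,B)=\sum_{x\in A,y\in B}N(x,y)$. Sums over $A$ run over clusters, and sums over $A\ne B$ over ordered pairs of clusters. Put
\[
T(x,y)=\P(x\lr y),\qquad \chi=\ip{\psi,T\psi},\qquad S_j=\E\sum_A|A|^j,\qquad S_*=\E\sum_{x\lr y}\dist(x,y).
\]
These are functions of $\beta$, and a prime denotes $\partial/\partial\beta$. Since $T,T'\ge0$, we have $S_2\asymp n\chi$ and $S_2'\asymp n\chi'$.

We fix a small $s=s(\rho)>0$. The constant in $O(s)$ depends only on $\rho$. Other constants $c,C$ may also depend on $s$, and $C_0$ is chosen last. We write whp for ``with probability tending to one''.

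The following facts hold for any symmetric intensity matrix $D$. Given $\C(x)=A$, the configuration off $A$ is percolation on $V\setminus A$. So if $F_i\ge0$ is an increasing function of the graph $\C(x_i)$, then
\begin{equation}\label{distinct}
\E\big[F_1\cdots F_k;\ \C(x_1),\dots,\C(x_k)\text{ distinct}\big]\le\E F_1\cdots\E F_k .
\end{equation}
In particular, if $F_x\ge0$ is an increasing function of $\C(x)$ for each $x$, then
\begin{equation}\label{var}
\operatorname{Var}\sum_xF_x\le\E\sum_A\Big(\sum_{x\in A}F_x\Big)^2 .
\end{equation}
The BK inequality gives the tree-graph inequalities of Aizenman and Newman \cite{AN}, as well as
\begin{equation}\label{bk}
T\le I+\beta DT,\qquad \E\Big[\binom{\dist(x,y)+1}{j};\,x\lr y\Big]\le T^{j+1}(x,y).
\end{equation}
For the second bound, cut a geodesic at $j$ of its vertices. Next, $v$ is joined to $y$ off a set $A$ with probability at least $T(v,y)-\sum_{w\in A}T(v,w)T(w,y)$. Taking $A=\C(x)$ and using the tree-graph inequality gives, as in \cite{AN},
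\begin{equation}\label{four}
0\le T(x,u)T(v,y)-\P(x\lr u,\ v\lr y,\ u\not\lr v)\le\sum_{z,w}T(x,z)T(u,z)T(z,w)T(v,w)T(y,w).
\end{equation}
Russo's formula then yields
\begin{equation}\label{russo}
TDT-T\Theta T\le T'\le TDT,\qquad\text{where }\ \Theta(z,w)=T(z,w)\,(TDT)(z,w).
\end{equation}

\subsection{Subsolutions}

Set
\[
\tau=\gamma n^{1/3}\to\infty,\qquad \ell=\gamma^{-1}\tau^{1/100}=n^{1/3}\tau^{-99/100},\qquad \beta^-=1-s^3\gamma,\qquad\beta^+=1+s^2\gamma .
\]
Let $\Pi=\psi\psi^{\mathsf T}/n$. Let $\mu_i\in[-1,1-\gamma]$, $i\ge2$, be the other eigenvalues of $D$, with eigenvectors $\phi_i$ orthonormal in $\ell^2$. Define
\[
G_\perp=\sum_{i\ge2}\frac{\phi_i\phi_i^{\mathsf T}}{1-\beta^+\mu_i},\qquad G=G_\perp+\ell\,\Pi .
\]
The denominators are at least $\gamma/2$, and $G\psi=\ell\psi$.

\begin{lem}\label{sub}
We have $G\ge0$. If $f,g\ge0$ and $g\le f+\beta^+Dg$, then
\begin{align}
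g&\le Gf+2\tau^{1/100}\ip{\psi,g}\psi,\label{sup}\\
\|g\|_q&\le(1+4qs)\ip{\psi,g}+\frac{2q}{s\gamma}\|f\|_q\qquad(2\le q\le22).\label{lq}
\end{align}
\end{lem}

\begin{proof}
Let $P=(I+D)/2$ and $\alpha=2\beta^+/(1+\beta^+)\le e^{s^2\gamma/2}$, so that $G_\perp=(1+\beta^+)^{-1}\sum_{k\ge0}\alpha^k(P^k-\Pi)$. The matrix $P^k-\Pi$ is positive semidefinite. Separating the eigenvalues $\mu_i\le1/2$ from the others shows that its diagonal entries, and hence the absolute values of all its entries, are at most $(3/4)^k+4\rho e^{-\gamma k/2}/d$.

Let $k_0=\lceil12\gamma^{-1}\log\tau\rceil$. Then $k_0\ge4\log n$, because $\gamma^{-1}\log(\gamma n^{1/3})$ decreases in $\gamma$ when $\tau\ge e$. Also $1/d\le\gamma^3=\tau^3/n$. So for $k\ge k_0$ the entries are $o(1/n)e^{-\gamma(k-k_0)/4}$. As $P^k\ge0$, we get $P^k-\Pi\ge-e^{-\gamma(k-k_0)_+/4}\Pi$ for every $k$. Summing gives $G_\perp\ge-C\gamma^{-1}\tau^{6s^2}(\log\tau)\Pi\ge-\ell\Pi$, so $G\ge0$.

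Put $F=f-(I-\beta^+D)g\ge0$. Then $g-\Pi g=G_\perp(f-F)\le G_\perp f+\ell\Pi F$ and $\Pi F=\Pi f+s^2\gamma\Pi g$. This proves \eqref{sup}.

For \eqref{lq}, let $\nu=(1+s)\ip{\psi,g}$, $h=(g-\nu\psi)_+$ and $U=\{h>0\}$. By Markov's inequality, $\ip{\psi^2,\mathbf 1_U}\le1/(1+s)$. The spectral gap therefore shows that $P_U=\mathbf 1_UP\mathbf 1_U$ has norm at most $1-s\gamma/4$ on $L^2$. It contracts $L^\infty$, so by interpolation its norm on $L^q$ is at most $1-s\gamma/(2q)$. We have $h\le f+s^2\gamma\nu\psi+\beta^+Dh$, and averaging this with $h$ gives
\[
h\le\tfrac12(f+s^2\gamma\nu\psi)+\beta^+P_Uh .
\]
For small $s$ we have $\beta^+(1-s\gamma/(2q))\le1-s\gamma/(4q)$. Hence $\|h\|_q\le2q(\|f\|_q+s^2\gamma\nu)/(s\gamma)$, and \eqref{lq} follows from $g\le\nu\psi+h$.
\end{proof}

Let $\beta\le\beta^+$. By \eqref{bk}, the lemma applies to $g=Tf$ for every $f\ge0$. We split $T$ into a local part and a spread-out part, in the spirit of \cite{HN}:
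\[
T\le G+H,\qquad H=(T-G)_+\le T .
\]
Applying \eqref{sup} with $f=\psi$, and then with $f$ a point mass, gives
\begin{equation}\label{crude}
T\psi\le C\tau^{1/100}(\chi+\ell),\qquad H\le C\tau^{1/50}(\chi+\ell)/n .
\end{equation}
Moreover $(I-\beta^+D)(T-G)\le(1+s^2\gamma\ell)\Pi$, so $H\le2\gamma\ell\Pi+\beta^+DH$. Applying \eqref{lq} to a column of $H$ gives
\begin{equation}\label{column}
\Big(n\sum_xH(x,y)^2\Big)^{1/2}\le(1+8s)(T\psi)(y)+C\ell,\qquad\text{whence}\qquad\|H\|_\HS\le(1+8s)\|T\psi\|_2+C\ell .
\end{equation}

\subsection{The susceptibility}

\begin{prop}\label{chi}
For a suitable constant $\eps_0>0$, define $\beta_*$ by $\chi(\beta_*)=\eps_0n^{1/3}$. Then $\beta^-<\beta_*\le1+3s^3\gamma$. For $\beta\in[\beta^-,\beta_*]$ and $2\le q\le22$,
\[
\chi'=(1+O(s))\chi^2,\qquad\|T\psi\|_q\le(1+O(s))\chi,\qquad\|Tf\|_q\le C\chi\|f\|_q .
\]
For every $\beta<\beta_*$ we have $\|T\|\le C/(\beta_*-\beta)$. Finally, for $0<\xi\le1$,
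\begin{equation}\label{start}
0\le\frac1\xi-\chi(1-\xi)\le\frac C{\xi^2}\Big(\frac1{d\gamma^2}+\frac1{n\xi^2}\Big).
\end{equation}
\end{prop}

\begin{proof}
Let $\nabla(z)=\sum_w\Theta(z,w)=(TDT^2)(z,z)$. By \eqref{russo} and the symmetry of $\Theta$,
\begin{equation}\label{diff}
0\le\ip{T\psi,DT\psi}-\chi'\le\ip{(T\psi)^2,\nabla}.
\end{equation}
Since $D(z,z)=0$, we have $\sum_{i\ge2}\mu_i\phi_i(z)^2\le0$. Also $\sum_{i\ge2}\mu_i^2\phi_i(z)^2\le\rho/d$. Subtracting the first of these sums, we find for $\beta\le\beta^+$ that
\begin{equation}\label{rw}
\sum_{i\ge2}\frac{\mu_i\phi_i(z)^2}{(1-\beta\mu_i)^3}\le\frac C{d\,(\gamma+(1-\beta)_+)^3}.
\end{equation}

First let $\beta=1-\xi<1$. Then $T\le(I-\beta D)^{-1}$, so $T\psi=\psi/\xi-e$ with $e\ge0$, and $\nabla\le C/(d(\gamma+\xi)^3)+C/(n\xi^3)$. Put $\bar e=\ip{\psi,e}=1/\xi-\chi$. By \eqref{diff}, $\bar e'\le2\bar e/\xi+\xi^{-2}\max\nabla$, that is, $(\xi^2\bar e)'\le\max\nabla$. Integrating from $\beta=0$ proves \eqref{start}. If $C_0$ is large, it follows that
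\[
1/(2s^3\gamma)\le\chi(\beta^-)\le1/(s^3\gamma).
\]
In particular $\beta_*>\beta^-$.

Now let $\beta^-\le\beta\le\min(\beta_*,\beta^+)$. As $\chi\ge1/(2s^3\gamma)$, \eqref{lq} gives the bound on $\|T\psi\|_q$. It also gives $\|Tf\|_q\le C(\ip{T\psi,|f|}+\|f\|_q/\gamma)\le C\chi\|f\|_q$. Since $|\ip{T\psi,DT\psi}-\chi^2|\le\|T\psi\|_2^2-\chi^2=O(s)\chi^2$, it remains to bound $\nabla$.

Replace each $T$ in $\nabla(z)$ by $G+H$ and expand. By \eqref{rw}, the term with three factors $G$ is at most $C/(d\gamma^3)+C\ell^3/n$. In a term containing both $G$ and $H$, bound one factor $H$ entrywise by \eqref{crude}, and use row sums for the other factors. The row sums are at most $C\ell$ for $G$ and $C\tau^{1/100}n^{1/3}$ for $H$. Such a term is thus $O(\tau^{3/100}\ell n^{-1/3})=o(1)$. By \eqref{column}, the last term satisfies
\[
(HDH^2)(z,z)\le\|H\|_\HS\sum_xH(x,z)^2\le C(\chi+\ell)\big((T\psi)(z)+\ell\big)^2/n .
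\]
Using $\|T\psi\|_4\le C\chi$, we obtain $\ip{(T\psi)^2,\nabla}\le C\chi^2(1/C_0+\eps_0^3+o(1))$. This is at most $s\chi^2$ if $\eps_0$ is small and $C_0$ is large.

Thus $\chi'=(1+O(s))\chi^2\ge\chi^2/2$ on $[\beta^-,\min(\beta_*,\beta^+)]$. This interval therefore has length at most $2/\chi(\beta^-)\le4s^3\gamma$, which forces $\beta_*\le1+3s^3\gamma<\beta^+$. For $\beta\in[\beta^-,\beta_*)$, integration gives $\chi\le2/(\beta_*-\beta)$. For $\beta<\beta^-$ we have $\|T\|\le1/(1-\beta)\le4/(\beta_*-\beta)$.
\end{proof}

\section{Volumes and distances}\label{s:vol}

Let $o$ be a uniform vertex, and explore $\C(o)$ in breadth-first order. A step consists of revealing the numbers of edges from the current vertex to all undiscovered vertices. Stop after $v$ steps, or earlier if the cluster is exhausted. As a function of $\beta$, the probability of a transcript is proportional to
\begin{equation}\label{lik}
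\beta^Xe^{-\beta\Lambda},
\end{equation}
where $X$ is the number of edges found and $\Lambda\le\rho\min(|\C(o)|,v)$ is the sum of $D$ over the inspected pairs. We use \eqref{lik} in three ways. The first is an inequality of the type due to Newman \cite{Ne}. The second is the relative entropy method of Dewan and Muirhead \cite{DM} and Hutchcroft \cite{Hu}. The third replaces the estimate on long thin clusters of Nachmias and Peres \cite{NP}, whose hypotheses are uniform in the starting vertex.

\begin{lem}\label{moments}
For $\beta\in[\beta^-,\beta_*]$ and $2\le j\le12$ we have $S_j\le Cn\chi^{2j-3}$. Moreover $S_3\asymp n\chi^3$ and $S_*\asymp n\chi^2$. If $\G_n$ is regular, then $S_3=(1+O(s))n\chi^3$ and $S_*=(1+O(s))n\chi^2$.
\end{lem}

\begin{proof}
The tree-graph inequality bounds $\E|\C(x)|^{j-1}$ by a sum over binary trees with $j-1$ leaves. Each tree represents a function of $x$ built from $T1$ by the operation $(f,g)\mapsto T(fg)$, with $2j-3$ factors $T$ in all. Estimate a subtree with $i$ leaves in $L^{2(j-1)/i}$, using H\"older's inequality and Proposition \ref{chi}. This proves the first claim. For $j=3$ the bound reads $S_3\le n\ip{1,(T1)^3}$. By \eqref{bk}, also $S_*\le n\|T1\|_2^2$.

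For the lower bounds, run the exploration to its end. The score $X/\beta-\Lambda$ has mean zero and variance $\E\Lambda/\beta\le\rho S_2/(n\beta)$. Its covariance with $|\C(o)|$ is $S_2'/n$. By Cauchy--Schwarz, $S_3\ge\beta(S_2')^2/(\rho S_2)$. Finally, $\beta S_2'$ is the expected number of open edges pivotal for $x\lr y$, summed over $x$ and $y$. Such edges lie on every geodesic, so $S_*\ge\beta S_2'$. All claims now follow from Proposition \ref{chi}; for regular graphs we may use $\rho=1$ and $\psi=1$.
\end{proof}

Write $\mathcal B(x,r)$ for the ball of radius $r$ around $x$ in $\omega_\beta$.

\begin{lem}\label{volume}
Fix $R>0$ and $\zeta\in(0,1/2)$, and let $\beta\le\beta_*+Rn^{-1/3}$. Constants in this lemma may depend on $R$.
\begin{itemize}
\item[(a)] For $1\le v\le n^{2/3}$ we have $\P(|\C(o)|\ge v)\le Cv^{-1/2}$. Consequently $n^{-2/3}|\C_1|$ is tight, and $\E\sum_{|A|\le v}|A|^j\le C_jnv^{j-3/2}$ for real $j>3/2$.
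\item[(b)] There is a tight sequence of random variables $\Xi_n$ such that, for all $x$, writing $z_x=n^{-2/3}|\C(x)|$,
\[
|\mathcal B(x,\Xi_nz^\zeta n^{1/3})|\ge zn^{2/3}\quad\text{for }0<z\le\tfrac14\min(1,z_x),\qquad\diam\C(x)\le\Xi_nz_x^\zeta n^{1/3}.
\]
\end{itemize}
\end{lem}

\begin{proof}
(a) We prove the tail bound for all $v\ge1$ and $\beta\le\beta_*+Rv^{-1/2}$. We may assume that $v\ge9$ and $\beta=\beta_*+Rv^{-1/2}$. At $\tilde\beta=\beta_*-v^{-1/2}$ we have $\E|\C(o)|\le C\sqrt v$, by Proposition \ref{chi}. By \eqref{lik}, the relative entropy of the transcript at $\tilde\beta$ with respect to that at $\beta$ is at most $\E_{\tilde\beta}[\Lambda](\beta-\tilde\beta)^2/\beta\le Cv^{-1/2}$. Relative entropy dominates the squared Hellinger distance, so
\[
\P_\beta(|\C(o)|\ge v)\le2\P_{\tilde\beta}(|\C(o)|\ge v)+Cv^{-1/2}\le Cv^{-1/2}.
\]
The moment bound follows by summation. Tightness follows because the expected number of vertices in clusters of size at least $n^{2/3}$ is $O(n^{2/3})$.

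(b) We first show that for integers $v\le n^{2/3}$ and all $r\ge0$,
\begin{equation}\label{thin}
\P\big(|\C(o)|\ge2v,\ |\mathcal B(o,r)|<v\big)\le Cv^{-1/2}e^{-cr/\sqrt v}.
\end{equation}
This is trivial for bounded $v$, so let $v$ be large. Run $2v$ steps, and let $Y$ count the processed vertices at distance more than $r$ from $o$. On the event in \eqref{thin} we have $Y\ge v$. Take $h=(2R+4)v^{-1/2}$, so that $\beta e^{-h}\le\beta_*-v^{-1/2}$. The geometric mean of \eqref{lik} at $\beta e^h$ and $\beta e^{-h}$ is $\beta^Xe^{-\beta\Lambda\cosh h}$, and $\Lambda(\cosh h-1)\le C$. Hence
\[
\E_\beta Y\le C\big(\E_{\beta e^h}Y\cdot\E_{\beta e^{-h}}Y\big)^{1/2}.
\]
Since $Y\le\min(|\C(o)|,2v)$, the proof of (a) gives $\E_{\beta e^h}Y\le C\sqrt v$. At $\beta e^{-h}$ we have $\|T\|\le\nu:=C\sqrt v$. Multiplying the second bound in \eqref{bk} by $(2\nu)^{-j}$ and summing over $j$ gives
\[
\E\sum_{y\in\C(o)}\Big(1+\frac1{2\nu}\Big)^{\dist(o,y)}\le2\nu .
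\]
So $\E_{\beta e^{-h}}Y\le C\sqrt v\,e^{-cr/\sqrt v}$, and Markov's inequality proves \eqref{thin}.

Now let $v_j=2^j=z_jn^{2/3}\le n^{2/3}$, and $r_j=az_j^\zeta n^{1/3}$ with $a$ large. Call $x$ \emph{$j$-bad} if $|\C(x)|\ge2v_j$ and $|\mathcal B(x,r_j)|<v_j$. By \eqref{thin}, the probability that for some $j$ there are at least $v_j/2$ such vertices is at most
\[
C\sum_jz_j^{-3/2}\exp(-caz_j^{\zeta-1/2}).
\]
This tends to $0$ as $a\to\infty$, uniformly in $n$. Off this event, $|\mathcal B(x,r_1+\dots+r_j)|\ge v_j$ whenever $|\C(x)|\ge2v_j$. Indeed, by induction the ball of radius $r_1+\dots+r_{j-1}$ has at least $v_j/2$ vertices, so one of them is not $j$-bad. As $r_1+\dots+r_j=O(r_j)$, the first claim follows.

For the second, take $z=\frac14\min(1,z_x)$. At most $4\max(1,z_x)$ disjoint balls of the corresponding radius fit along a geodesic in $\C(x)$. Since $\max_xz_x$ is tight, the claim follows after enlarging $\Xi_n$.
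\end{proof}

\section{Merging rates of subcritical clusters}\label{s:merge}

Two clusters $A$ and $B$ merge at rate $D(A,B)$. We show that this rate is typically close to $\kappa|A||B|/n$ for a deterministic $\kappa$. Put $N_\kappa=D-\kappa J/n$. Call a sequence $\beta$ \emph{barely subcritical} if $K=n^{1/3}/\chi(\beta)$ satisfies $K\to\infty$ and $K=O(\tau^{1/10})$. Then $\beta\in[\beta^-,\beta_*]$ and $\ell=o(\chi)$.

\subsection{Two lemmas}

\begin{lem}\label{hs}
Let $\beta$ be barely subcritical, and let $\tilde T(x,y)=\P(x\lr y,\ |\C(x)|\ge\chi^2/K^2)$. Then $\tr T^4\le C\chi^4$ and $\|\tilde T\|_\HS\le(1+O(s))\chi$.
\end{lem}

\begin{proof}
Since $\sum_i\mu_i^2\le\rho n/d$ and $d\gamma^3\ge1$,
\[
\|G^2\|_\HS^2=\tr G^4\le\ell^4+C\sum_{i\ge2}(1+\mu_i^2\gamma^{-4})\le Cn/\gamma=CK^4\chi^4/\tau .
\]
By \eqref{column}, $\|H\|_\HS\le(1+O(s))\chi$. The first claim follows from $0\le T\le G+H$.

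By Markov's inequality, the tree-graph inequality and \eqref{crude}, we have $\tilde T\le CK^2\tau^{1/100}T^2/\chi$. Also by \eqref{crude}, $T^2\le G^2+C\tau^{3/100}\chi^2J/n$. So $\tilde T\le Y+yJ$, where $Y\ge0$,
\[
\|Y\|_\HS\le CK^4\tau^{-49/100}\chi=o(\chi),\qquad y=CK^2\tau^{1/25}\chi/n .
\]
Combining this with $\tilde T\le G+H$ gives $\tilde T\le H+Y+\min(G,y)$. Finally, $\|\min(G,y)\|_\HS^2\le y\,G(V,V)\le Cyn\ell=o(\chi^2)$.
\end{proof}

The next lemma concerns an arbitrary finite vertex set. We will apply it to a graph whose vertices are clusters.

\begin{lem}\label{quenched}
Let $W\ge0$ and $N$ be symmetric matrices with zero diagonal. Suppose that $\|W\|\le1-\xi$, that $\|W\|_\HS,\|N\|_\HS\le h$, and that every row of $W$ has Euclidean norm at most $r\le1$. Let $\Gamma=(I-W)^{-1}$. The Poisson multigraph with intensities $W$, whose two-point function we denote by $T^W$, satisfies $T^W\le\Gamma$ and
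\[
\|\Gamma-T^W\|_\HS+\Big|\E\sum_{A\ne B}N(A,B)^2-\tr(N\Gamma N\Gamma)\Big|\le C(\xi,h)\sqrt r .
\]
\end{lem}

\begin{proof}
Counting paths gives $T^W\le\Gamma$. Write $|Y_z|$ for the Euclidean norm of row $z$ of a matrix $Y$. The matrix $\Gamma-I=W\Gamma$ is symmetric, and its row $z$ has norm at most $C|W_z|\le Cr$.

Let $Y\ge0$ be symmetric with zero diagonal and $\|Y\|_\HS\le h$, and put $Z=\Gamma Y\Gamma$. Writing $\Gamma=I+W\Gamma$ gives $Z(z,z)\le Cr(|Y_z|+|W_z|)$. Therefore
\begin{equation}\label{err}
\sum_{z,w}\Gamma(z,w)Z(z,w)^2\le\sum_zZ(z,z)^2+Cr\|Z\|_\HS^2\le Cr .
\end{equation}

For $t\in[0,1]$, let $\Gamma_t=(I-tW)^{-1}$ and $\Delta_t=\Gamma_t-T^{tW}\ge0$. We have $\Gamma_t'=\Gamma_tW\Gamma_t$, so by \eqref{russo},
\[
\Delta_t'\le\Delta_tW\Gamma+\Gamma W\Delta_t+\Gamma\bar\Theta\Gamma,\qquad\bar\Theta(z,w)=\Gamma(z,w)(\Gamma W\Gamma)(z,w).
\]
By \eqref{err} with $Y=W$, we have $\|\bar\Theta\|_\HS\le C\sqrt r$. Gronwall's lemma gives $\|\Delta_1\|_\HS\le C\sqrt r$.

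The expectation in the statement equals $\sum N(a,b)N(a',b')\P(a\lr a',\,b\lr b',\,a\not\lr b)$. Let $Y$ be the entrywise absolute value of $N$. By \eqref{four}, replacing the probability by $\Gamma(a,a')\Gamma(b,b')$ changes the sum by at most $2\tr(Y\Delta_1Y\Gamma)$ plus the left side of \eqref{err}. Both are $O(\sqrt r)$.
\end{proof}

\subsection{The rates are multiplicative}

\begin{prop}\label{equi}
If $\beta$ is barely subcritical, there is a deterministic sequence $\kappa\asymp1$ such that
\[
\E\sum_{A\ne B}|A||B|\,|N_\kappa(A,B)|=o(n\chi^2).
\]
\end{prop}

\begin{proof}
Fix a large $L\ge1/s$. We prove the bound $CL^{-1/2}n\chi^2$ for large $n$, with some $\kappa\in[1/C,C]$ and with $C$ independent of $L$. Letting $L\to\infty$ slowly then gives the result. Terms that tend to zero with $n$ may depend on $L$.

Let $\chi_0=\chi(\beta)/L$, and in this proof let $K=n^{1/3}/\chi_0$. For $j\in\{1,10,L,2L\}$, let \emph{level $j$} be the parameter $\beta^{(j)}$ with $\chi(\beta^{(j)})=j\chi_0$. Thus $\beta$ is level $L$. The numbers $t_j=\chi_0(\beta^{(j)}-\beta^{(1)})$ satisfy
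\begin{equation}\label{times}
t_j-t_i=(1+O(s))(1/i-1/j)\qquad(i<j).
\end{equation}
We call the clusters at level $1$ \emph{blobs}. For $f\in\{1,\psi\}$ and disjoint sets $A,B$, put
\[
m_f(A)=f(A)/\sqrt{n\chi_0},\qquad Q(A,B)=D(A,B)/\chi_0 .
\]
Let $U_f(j)=\sum_Am_f(A)^2$ at level $j$, and $u_f(j)=\E U_f(j)$. Then $u_\psi(j)=j$ and $u_1(j)\asymp j$. By \eqref{var} and Lemma \ref{moments},
\begin{equation}\label{conc}
\operatorname{Var}U_f(j)\le\E\sum_Am_f(A)^4\le C_LK^{-3}.
\end{equation}

\medskip\noindent\textbf{Step 1: discarding some blobs.}
Call a set \emph{large} if it has at least $\chi_0^2/K$ vertices, and \emph{small} otherwise. Let $F_j=\sum Q(A,B)^2$, summed over pairs of distinct large clusters at level $j$. By \eqref{distinct} and Lemma \ref{hs},
\[
\E F_j\le\chi_0^{-2}\tr(D\tilde TD\tilde T)\le Cj^2 .
\]
A large blob $a$ is \emph{exceptional} if $\sum_bQ(a,b)^2>1/K$, where $b$ ranges over the other large blobs. Otherwise it is \emph{good}. There are at most $KF_1$ exceptional blobs. By \eqref{conc}, the clusters containing them contribute at most $KF_1\max_Am_f(A)^2=O_\P(K^{-1/2})$ to $U_f(j)$.

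Say that $x$ and $y$ are \emph{linked} at level $j$ if they are joined by an open path contained in the union of the large blobs. We claim that
\begin{equation}\label{unlinked}
\E\,\#\{(x,y):x\lr y,\ x\text{ and }y\text{ not linked}\}=o(n\chi_0).
\end{equation}
For such a pair, a connecting path meets a small blob $a$. Its portions before the first visit and after the last visit to $a$ are disjoint. Each portion is either trivial, or consists of a sprinkled edge at $a$ and a path off $a$. Conditioning on $a$ and using BK, we bound the expectation by $\E\sum_{a\text{ small}}w(a)^2$, where $w=1+(\beta^{(j)}-\beta^{(1)})DT_{\beta^{(j)}}1$. We have $\|w\|_4\le CL$. By \eqref{trunc}, Lemma \ref{volume}(a) and Proposition \ref{chi}, the last expectation is at most $C_Ln\chi_0(R^2K^{-1/2}+R^{-2})$ for every $R$. This proves \eqref{unlinked}.

Call the components of the subgraph induced on the union of the good blobs \emph{good components}. Let $U_f^*(j)\le U_f(j)$ be the sum of $m_f^2$ over them at level $j$. We have shown that $U_f(j)-U_f^*(j)\to0$ in probability. With \eqref{conc}, this gives $U_f^*(j)-u_f(j)\to0$ in $L^1$.

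From now on, regard $m_f$ as a vector and $Q$ as a matrix with zero diagonal, both indexed by the good blobs. Given level $1$, the edges sprinkled between good blobs up to level $j$ form a Poisson multigraph with intensities $t_jQ$. Hence
\begin{equation}\label{det}
m_f^{\mathsf T}\,T^{t_jQ}\,m_f=u_f(j)+o_\P(1).
\end{equation}
In particular $|m_f|^2=u_f(1)+o_\P(1)$.

\medskip\noindent\textbf{Step 2: the spectrum of $Q$.}
Let $F=\|Q\|_\HS^2\le F_1$. In the expansion of $F^k$, let $F^{(k)}$ be the sum of the terms involving $2k$ distinct blobs. The rows of $Q$ have squared norm at most $1/K$, so $F^k-F^{(k)}\le4k^2K^{-1}F^{k-1}=o_\P(1)$. By \eqref{distinct} and Lemma \ref{hs}, $\E F^{(k)}\le(1+O(s))^k$. Markov's inequality, with $k$ arbitrarily large, shows that $F\le1+O(s)$ whp. All assertions in the rest of this step hold whp.

Let $\theta=\|Q\|$ be the top eigenvalue, let $\varphi\ge0$ be a unit eigenvector for it, and let $\pi_f=(\varphi^{\mathsf T}m_f)^2$. If $t_L\theta<1$, then \eqref{det} gives $L\le|m_\psi|^2/(1-t_L\theta)+o(1)$. So in all cases $t_L\theta\ge1-2/L$, and therefore $\theta=1+O(s)$. The other eigenvalues have squares at most $F-\theta^2=O(s)$, so they lie in $[-1/4,1/4]$. For $0\le t\le2$ with $t\theta<1$ it follows that
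\begin{equation}\label{split}
(I-tQ)^{-1}=\frac{\varphi\varphi^{\mathsf T}}{1-t\theta}+\Gamma_\perp,\qquad\Gamma_\perp\text{ positive semidefinite},\quad\|\Gamma_\perp\|\le2 .
\end{equation}

By \eqref{times}, $t_{10}\theta\le19/20$. So \eqref{det} and \eqref{split} give $10\le20\pi_\psi+2+o(1)$, whence $\pi_\psi\ge1/3$. As $\varphi\ge0$, also $\pi_1\asymp1$.

Next, $t_{2L}\theta\le1-1/(10L)$. Otherwise, choose $t<t_{2L}$ with $t\theta=1-1/(10L)$. Lemma \ref{quenched} and \eqref{split} would give $m_\psi^{\mathsf T}T^{t_{2L}Q}m_\psi\ge m_\psi^{\mathsf T}T^{tQ}m_\psi\ge10L/3-o(1)$, contradicting \eqref{det}.

We may thus apply Lemma \ref{quenched} at levels $j=L$ and $j=2L$. It gives $u_1(j)=\pi_1/(1-t_j\theta)+O(1)$, that is,
\[
\frac{1-t_j\theta}{\pi_1}=\frac1{u_1(j)}+O(L^{-2}).
\]
Subtract these two identities and divide by $t_{2L}-t_L\asymp1/L$. The result is
\[
\frac\theta{\pi_1}=\kappa+O(1/L),\qquad\text{where }\ \kappa:=\frac{1/u_1(L)-1/u_1(2L)}{t_{2L}-t_L}.
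\]
The number $\kappa$ is deterministic, and $\kappa\asymp1$ because $\theta/\pi_1\asymp1$.

\medskip\noindent\textbf{Step 3: the rates between good components.}
Let $\mathsf N=Q-\kappa m_1m_1^{\mathsf T}$. Its off-diagonal entries are $N_\kappa(a,b)/\chi_0$. Whp, $\|\mathsf N\|_\HS\le C$ and $\varphi^{\mathsf T}\mathsf N\varphi=\theta-\kappa\pi_1=O(1/L)$. With $\Gamma=(I-t_LQ)^{-1}$, \eqref{split} gives
\[
\tr(\mathsf N\Gamma\mathsf N\Gamma)\le CL^2(\varphi^{\mathsf T}\mathsf N\varphi)^2+CL|\mathsf N\varphi|^2+C\|\mathsf N\|_\HS^2\le CL .
\]
The diagonal of $\mathsf N$ has Hilbert--Schmidt norm $o_\P(1)$ by \eqref{conc}, so it may be deleted. Let $\Sigma$ be the sum of $N_\kappa(A^*,B^*)^2/\chi_0^2$ over pairs of distinct good components at level $L$. By Lemma \ref{quenched}, whp the conditional expectation of $\Sigma$ given level $1$ is at most $CL$.

\medskip\noindent\textbf{Step 4: the rates between clusters.}
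For a cluster $A$ at level $L$, let $\hat A$ be a largest class of mutually linked vertices in $A$, or the empty set if there is none. Put $U=U_1(L)$ and
\[
Y=\sum_{A\ne B}m_1(A)m_1(B)\,|N_\kappa(\hat A,\hat B)|/\chi_0 .
\]
By Cauchy--Schwarz, $Y\le U(\sqrt{F_L}+\kappa U)$. This bound is uniformly integrable, by \eqref{conc} and $\E F_L\le CL^2$. By Step 1 and Cauchy--Schwarz again, the terms of $Y$ in which $A$ or $B$ contains an exceptional blob sum to $o_\P(1)$. In every other nonzero term, $\hat A$ and $\hat B$ are good components, so these terms sum to at most $U\sqrt\Sigma$. Hence $\E Y\le CL^{3/2}$, which means that
\[
\E\sum_{A\ne B}|A||B|\,|N_\kappa(\hat A,\hat B)|\le CL^{-1/2}n\chi(\beta)^2 .
\]

It remains to remove the hats. Condition on $A$, including the level $1$ configuration inside it. This shows that the cost is at most $2\E\sum_A|A|\,g(A\setminus\hat A)$, where $g=(D+\kappa J/n)T_\beta1$ and $\|g\|_4\le C\chi(\beta)$. By \eqref{unlinked}, $\E\sum_A|A||A\setminus\hat A|=o(n\chi_0)$. Truncating $g$ as in \eqref{trunc} bounds the cost by $n\chi(\beta)^2(R\cdot o(1)+C/R)$ for every $R$, so it is negligible.
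\end{proof}

The estimate propagates up to $\beta_*$, and in a stronger form. From now on, $\beta_0$ is defined by $\chi(\beta_0)=n^{1/3}\tau^{-1/10}$, and $\kappa$ is given by Proposition \ref{equi} at $\beta_0$. The clusters of $\omega_{\beta_0}$ are called \emph{cells} and denoted by $a,b$.

\begin{cor}\label{propagate}
There is $\delta_n\to0$ such that, for all $\beta\in[\beta_0,\beta_*]$, the clusters $A,B$ of $\omega_\beta$ satisfy
\begin{equation}\label{fine}
\E\sum_{A\ne B}|A||B|\sum_{a\subseteq A,\,b\subseteq B}|N_\kappa(a,b)|\le\delta_nn\chi(\beta)^2 .
\end{equation}
Moreover, on this interval,
\begin{equation}\label{ode}
-(n/S_2)'=\kappa+O(\delta_n+\chi^3/n).
\end{equation}
\end{cor}

\begin{proof}
Condition on $a$ and $b$ being cells, and let $A\supseteq a$ and $B\supseteq b$ be their clusters at $\beta$. Suppose that $A\ne B$. Each vertex of $A\setminus a$ is reached from $a$ by a sprinkled edge followed by a path off $a\cup b$. The same holds for $B$, with disjoint paths. By BK, the left side of \eqref{fine} is at most $\E\sum_{a\ne b}|N_\kappa(a,b)|w(a)w(b)$, where $w=1+(\beta-\beta_0)DT_\beta1$. Here $\|w\|_4\le\nu:=C\chi(\beta)/\chi(\beta_0)$.

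Truncate $w$ at $R\nu$. By Proposition \ref{equi}, the truncated part contributes $R^2\nu^2\,o(n\chi(\beta_0)^2)$. By \eqref{distinct} and \eqref{trunc}, the rest contributes at most
\[
2n\ip{T_{\beta_0}w^>,(D+\kappa J/n)T_{\beta_0}w}\le Cn\chi(\beta_0)^2\nu^2/R .
\]
Letting $R\to\infty$ slowly proves \eqref{fine}. It follows that
\[
S_2'=\E\sum_{A\ne B}|A||B|D(A,B)=\frac\kappa n\,\E\sum_{A\ne B}|A|^2|B|^2+O(\delta_nn\chi^2).
\]
The last expectation lies between $S_2^2-S_4$ and $S_2^2$, and $S_4\le Cn\chi^5$. This gives \eqref{ode}.
\end{proof}

\section{The limit of the critical clusters}\label{s:limit}

We use the following result. Take finitely many compact metric spaces, called blobs, each with a probability measure and a weight $x_i>0$, and let $t>0$. Join each pair of distinct blobs $i,j$ independently, with probability $1-e^{-tx_ix_j}$, by an edge of length one. The endpoints of the edges are sampled independently from the measures of the blobs. Give blob $i$ total mass $x_i$. Let $u_i$ be the mean distance between two independent points of blob $i$, and let $\Delta$ be the largest diameter of a blob. Put $\sigma_k=\sum_ix_i^k$ and $\sigma_*=\sum_ix_i^2u_i$.

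\begin{thm}[Bhamidi, Broutin, Sen and Wang {\cite[Theorem 3.4]{BBSW}}]\label{bbsw}
Consider a sequence of such models with $\sigma_3/\sigma_2^3\to1$, $t-1/\sigma_2\to\lambda$ and $x_{\max}/\sigma_2\to0$. Suppose that, for some $\eta,r>0$, each of
\[
\frac{x_{\max}}{\sigma_2^{3/2+\eta}},\qquad\frac{\sigma_2^r}{x_{\min}},\qquad\frac{\Delta\,\sigma_2^{3/2-\eta}}{\sigma_*+\sigma_2},\qquad\frac{\sigma_2\,x_{\max}\Delta}{\sigma_*}
\]
tends to $0$. Then the components, ranked by mass and with distances multiplied by $\sigma_2^2/(\sigma_2+\sigma_*)$, converge in distribution to $\mathbf M^\lambda$ in the product Gromov--Hausdorff--Prokhorov topology.
\end{thm}

\subsection{The normalization}

Choose $K\to\infty$ so slowly that $K^{20}\delta_n\to0$ and $K^{20}\le\tau^{1/10}$. Define the barely subcritical parameter $\beta_1$ by $\chi(\beta_1)=\chi_1:=n^{1/3}/K$. With $S_2,S_3,S_*$ evaluated at $\beta_1$, set
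\begin{equation}\label{constants}
\beta_c=\beta_1+\frac n{\kappa S_2},\qquad\cm=\Big(\frac{n^2S_3}{S_2^3}\Big)^{1/3},\qquad\cd=\frac{\cm^2S_2^2}{nS_*},\qquad\cw=\frac{\cm^2}{\kappa d\,(e^{\beta_c/d}-1)},
\end{equation}
and $p_c=1-e^{-\beta_c/d}$. Integrating \eqref{ode}, with $\chi^3\le2\chi\chi'$, gives
\begin{equation}\label{location}
\kappa(\beta_c-\beta)=\frac n{S_2(\beta)}+O\Big(\frac{\chi(\beta)^2}n\Big)+o(n^{-1/3})\qquad\text{for }\beta\in[\beta_1,\beta_*].
\end{equation}
In particular $\beta_c=\beta_*+O(n^{-1/3})$. By Lemma \ref{moments}, $\cm,\cd,\cw\asymp1$. The probability $p$ in Theorem \ref{main} corresponds to $\beta=\beta_1+\eps$, where
\begin{equation}\label{eps}
\kappa\eps=n/S_2+\cm^2(\lambda+o(1))n^{-1/3},\qquad\text{so that }\ \eps\asymp Kn^{-1/3}.
\end{equation}
Lemma \ref{volume} applies at each of $\beta_0$, $\beta_1$ and $\beta$.

In this section, \emph{blobs} are the clusters of $\omega_{\beta_1}$, with their graph distance $\dist_1$ and uniform measure. A blob is \emph{large} if it has at least $K^{-10}n^{2/3}$ vertices. Let $\bar\omega\subseteq\omega_\beta$ consist of the large blobs and the sprinkled edges that join two distinct large blobs. Let $\bar\C_1,\bar\C_2,\dots$ be its components in decreasing order of size, and $\overline{\dist}$ its graph distance.

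\subsection{Convergence of the graph of large blobs}

\begin{lem}\label{barlimit}
Rescaled as in Theorem \ref{main}, the sequence $(\bar\C_i)_{i\ge1}$ converges in distribution to $\mathbf M^\lambda$ in the product topology.
\end{lem}

\begin{proof}
We first check the hypotheses of Theorem \ref{bbsw} for the large blobs, with
\[
x_A=\cm|A|n^{-2/3},\qquad t=\kappa\eps n^{1/3}/\cm^2 .
\]
By Lemma \ref{volume}(a), the blobs that are not large contribute at most $Cn\chi_1K^{-4}$ to $S_2$. They contribute at most $Cn\chi_1^3K^{-8}$ to $S_3$. Since $\E\sum_{x\lr y}\dist_1(x,y)^2\le Cn\chi_1^3$ by \eqref{bk}, Cauchy--Schwarz shows that they contribute $o(n\chi_1^2)$ to $S_*$. By \eqref{var} and Lemma \ref{moments}, the sums $\sum_A|A|^2$ and $\sum_A|A|^3$ have relative standard deviation $O(K^{-3/2})$.

For the distances, put $h=K^{1/2}\chi_1$ and, on connected pairs, write
\[
\dist_1=h-(h-\dist_1)_++(\dist_1-h)_+ .
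\]
The first two terms give increasing functions of the clusters. By \eqref{var}, their sums over connected pairs have standard deviation at most $h\sqrt{S_4}=o(n\chi_1^2)$. The sum of the third term has mean at most $Cn\chi_1^3/h=o(n\chi_1^2)$. Altogether,
\[
\sigma_2=\frac{\cm^2S_2}{n^{4/3}}\big(1+O_\P(K^{-3/2})\big)\asymp\frac1K,\qquad
\sigma_3=\frac{\cm^3S_3}{n^2}(1+o_\P(1)),\qquad
\sigma_*=\frac{\cm^2S_*}{n^{4/3}}(1+o_\P(1))\asymp\frac{n^{1/3}}{K^2}.
\]
By \eqref{constants} and \eqref{eps}, we obtain, in probability, $\sigma_3/\sigma_2^3\to1$, $t-1/\sigma_2\to\lambda$ and $\sigma_2^2/(\sigma_2+\sigma_*)\sim\cd n^{-1/3}$.

The bound on $S_{12}$ gives $x_{\max}=O_\P(K^{-7/4})$. Lemma \ref{volume}(b) with $\zeta=3/7$ then gives $\Delta=O_\P(K^{-3/4}n^{1/3})$. Also $x_{\min}\ge cK^{-10}$. So the remaining hypotheses hold in probability with $\eta=1/8$ and $r=11$. Passing to almost surely convergent subsequences, we may apply Theorem \ref{bbsw} conditionally on $\omega_{\beta_1}$.

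Now let $\omega^\times$ be obtained from the large blobs by adding a Poisson number of edges, of mean $\kappa\eps/n$, between each pair of vertices lying in distinct large blobs. The total intensity between blobs $A$ and $B$ is $tx_Ax_B$. Keeping one uniformly chosen edge for each pair of adjacent blobs therefore gives the model of Theorem \ref{bbsw}. The number of edges so removed has conditional mean at most $t^2\sigma_2^2=O_\P(1)$, and each removal changes distances by at most $2\Delta$. So the conclusion of the lemma holds for $\omega^\times$.

Finally, condition on $\omega_{\beta_0}$ and $\omega_{\beta_1}$, and consider cells $a,b$ in distinct large blobs. The numbers of edges between them in $\bar\omega$ and in $\omega^\times$ are Poisson, with means differing by $\eps|N_\kappa(a,b)|$. By \eqref{fine}, the sum of these differences has expectation at most
\[
\eps\,(K^{10}n^{-2/3})^2\,\delta_nn\chi_1^2\le CK^{19}\delta_n\to0 .
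\]
So we may couple the two graphs so that whp all these numbers agree. Their components then have the same vertex sets, and corresponding edges have their endpoints in the same cells.

By Lemma \ref{volume}(a), the large blobs contain $O_\P(K^5n^{2/3})$ vertices, so there are $O_\P(K^{11})$ added edges. The argument used for $\Delta$, applied at $\beta_0$, shows that all cells have diameter $O_\P(\tau^{-3/40}n^{1/3})=O_\P(K^{-15}n^{1/3})$. Hence distances in the two graphs differ by $O_\P(K^{-4}n^{1/3})$, uniformly.
\end{proof}

\subsection{Comparison of distances}

\begin{lem}\label{compare}
All but $o_\P(n^{4/3})$ of the pairs $(x,y)$ that are connected in $\omega_\beta$ are connected in $\bar\omega$ and satisfy
\[
0\le\overline{\dist}(x,y)-\dist(x,y)\le K^{-1/10}n^{1/3}.
\]
\end{lem}

\begin{proof}
By Lemma \ref{volume}, there are $O_\P(n^{4/3})$ connected pairs, all at distance $O_\P(n^{1/3})$. Only $O_\P(n^{4/3}/K)$ pairs lie within a single blob, and we discard them. For each connected pair, fix a geodesic as a function of $\omega_\beta$. Given $\omega_\beta$, its edges are sprinkled independently with probability $\eps/\beta=O(Kn^{-1/3})$.

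Consider one geodesic. The conditional probability that two of its sprinkled edges lie within distance $K^{-3}n^{1/3}$ of each other, or that one lies within this distance of an end, is $O_\P(1/K)$. The conditional probability that it has more than $K^{7/6}$ sprinkled edges is $O_\P(K^{-1/6})$. These bounds are uniform over pairs, so we may discard the pairs for which one of these events occurs.

For a remaining pair, the sprinkled edges cut the geodesic into segments of length at least $K^{-3}n^{1/3}$, and each segment is a geodesic of its blob. By Lemma \ref{volume}(b) with $\zeta=3/7$, blobs that are not large have diameter $O_\P(K^{-30/7}n^{1/3})$. So whp all these geodesics stay in large blobs.

Their only edges missing from $\bar\omega$ are then sprinkled edges $uv$ with both ends in the same blob. Replace each such edge by a path of length $\dist_1(u,v)$. Let $r=K^{-4/3}n^{1/3}$. The replacements of length at most $r$ add at most $K^{7/6}r=K^{-1/6}n^{1/3}$ to a geodesic. We sum the longer ones over the whole graph. By \eqref{bk} with $j=3$ and Lemma \ref{hs}, their total length has expectation at most
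\[
\eps\sum_{u,v}D(u,v)\,\E[\dist_1(u,v);\ r<\dist_1(u,v)<\infty]\le C\eps r^{-2}\tr(DT_{\beta_1}^4)\le CK^{-1/3}n^{1/3}.
\]
This proves the upper bound. The lower bound holds because $\bar\omega\subseteq\omega_\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For a cluster $A$ of $\omega_\beta$, let $\hat A$ be a largest component of $\bar\omega$ inside it, or the empty set if there is none. By Lemma \ref{compare}, $\sum_A|A||A\setminus\hat A|=o_\P(n^{4/3})$, so $\max_A|A\setminus\hat A|=o_\P(n^{2/3})$. The limiting masses in Lemma \ref{barlimit} are positive and distinct. Hence, for each fixed $i$, whp $\bar\C_i\subseteq\C_i$, and $|\C_i\setminus\bar\C_i|=o_\P(n^{2/3})$.

We pass from most pairs to all pairs by means of lower mass bounds, as in \cite{ALW}. Fix $\eta>0$. By Lemma \ref{volume}(b), the smallest volume of a ball of radius $\eta n^{1/3}$ in $\C_i$, divided by $n^{2/3}$, is bounded away from zero in probability. So whp every such ball meets $\bar\C_i$. The same volume bound holds for $\overline{\dist}$-balls in $\bar\C_i$, by Lemma \ref{barlimit} and because the limit measure has full support. Thus whp, for all $x,y\in\bar\C_i$, the $\overline{\dist}$-balls of radius $\eta n^{1/3}$ around $x$ and $y$ contain a pair satisfying the conclusion of Lemma \ref{compare}. It follows that
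\[
0\le\overline{\dist}(x,y)-\dist(x,y)\le(4\eta+K^{-1/10})n^{1/3}.
\]
As $\eta$ is arbitrary, the Gromov--Hausdorff--Prokhorov distance between the rescaled $\C_i$ and $\bar\C_i$ tends to zero in probability. This proves convergence in the product topology.

Let $z_i=n^{-2/3}|\C_i|$. By Lemma \ref{volume}(a), for $j>3/2$ and $\eta\le1$ we have $\E\sum_iz_i^j\mathbf 1_{\{z_i\le\eta\}}\le C_j\eta^{j-3/2}$, and the number of $i$ with $z_i>\eta$ is tight. So $\sum_{i>k}z_i^j\to0$ in probability, as first $n\to\infty$ and then $k\to\infty$. Given $q>3$, choose $\zeta<1/2$ with $q\zeta>3/2$. By Lemma \ref{volume}(b),
\[
\sum_{i>k}(\diam M_i^n)^q\le C\,\Xi_n^q\sum_{i>k}z_i^{q\zeta}.
\]
The tails of the sequences of diameters and masses are thus uniformly small, in $\ell^q$ and $\ell^2$ respectively. By Fatou's lemma the same holds for the limit. Together with product convergence, this proves the theorem.
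\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
Now $\psi=1$ and $S_2=n\chi$. Since $d\gamma^3\to\infty$, Proposition \ref{chi} and Lemma \ref{moments} hold, for large $n$, with any smaller value of $s$. For each such value, $\beta_1$ eventually lies in the corresponding interval $[\beta^-,\beta_*]$. Therefore $\beta_1\to1$ and, at $\beta_1$,
\[
\chi'\sim\chi^2,\qquad S_3\sim n\chi^3,\qquad S_*\sim n\chi^2 .
\]
By \eqref{ode}, $\kappa\to1$. So $\cm,\cd,\cw\to1$, and they may be replaced by $1$.

Suppose also that $d\gamma^2/n^{1/3}\to\infty$, and fix a large $R$. By \eqref{start}, the parameter $\beta=1-Rn^{-1/3}$ satisfies $n^{1/3}/\chi(\beta)=R+O(R^{-2})+o(1)$, and so lies in $[\beta_1,\beta_*]$. Then \eqref{location} gives $n^{1/3}(\beta_c-1)=O(R^{-2})+o(1)$. As $R$ is arbitrary and $d\gg n^{1/3}$, we conclude that $dp_c=1+o(n^{-1/3})$.
\end{proof}

\section{Sharpness of the spectral condition}\label{s:sharp}

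We build an expander in which a small region becomes supercritical before the rest of the graph becomes critical.

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $k=\lceil c_1d^{2/3}\rceil$, $r=d-k$ and $p_1=(1+d^{-1/3})/(r-1)$. The graph $G(r+1,p_1)$ lies in the critical window, so the mean size of the cluster of a vertex is at most $C_1d^{1/3}$, for an absolute constant $C_1$ \cite{JS}. Fix $c_1$ so small that $kp_1C_1d^{1/3}\le1/2$ for all large $d$. Now fix such a $d$; constants below may depend on it.

Let $V$ consist of an even number of disjoint cliques of size $r+1$, together with a set $V_0$ of even size $|V_0|\sim\sqrt n$. On $V_0$, place an $r$-regular graph on which $p_1$-percolation whp has a cluster of at least $c\sqrt n$ vertices. A typical random regular graph will do, since $p_1>1/(r-1)$ \cite{Go}. Call all these edges \emph{internal}. Then add $k$ independent uniform perfect matchings of $V$.

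The number of repeated edges is asymptotically Poisson with bounded mean, so the result is simple with probability bounded away from zero. By Friedman's theorem \cite{Fr}, whp the union of the matchings has second eigenvalue at most $2\sqrt{k-1}+1\le k/2$. On these two events the graph is $d$-regular with $d_2\le r+k/2$, so $d\gamma^3\ge c_1^3/8$.

Suppose that $p\le p_1$. Explore a cluster of the graph induced on $V\setminus V_0$, one internal cluster at a time. For any realization of the matchings, this exploration is dominated by a branching process with bounded offspring of mean at most $1/2$. So whp all such clusters have size $O(\log n)$, and $|\C_1|=O(\sqrt n\log n)$.

Suppose that $p\ge p_1$. Condition on the open internal edges, and assume that they form a cluster $\mathcal K\subseteq V_0$ with $|\mathcal K|\ge c\sqrt n$. This holds whp, uniformly in $p\ge p_1$. Explore the cluster of a vertex $x$, revealing matching edges and their states one at a time. If $|\C(x)|>n^{3/5}$, at least $n^{3/5}/2$ matching edges are revealed. As long as fewer than $|\mathcal K|/2$ of them have landed in $\mathcal K$, the next one lands in $\mathcal K$ and is open with probability at least $cn^{-1/2}$. The probability that $|\mathcal K|/2$ of them land in $\mathcal K$ and are all closed is at most $e^{-c\sqrt n}$. So, averaging over the matchings, $\C(x)$ has more than $n^{3/5}$ vertices and avoids $\mathcal K$ with probability at most $Ce^{-cn^{1/10}}$.

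Sum this bound over all $x$ and over a grid of values $p\in[p_1,1]$ of spacing at most $n^{-2}$. By Markov's inequality, some realization of the matchings is simple, satisfies the eigenvalue bound, and has $\P(|\C_2|>n^{3/5})=o(1)$ uniformly on the grid. Changing $p$ by at most $n^{-2}$ changes the law of percolation by $O(1/n)$ in total variation, so the conclusion extends to all $p\ge p_1$.
\end{proof}

\section{Concluding remarks}

For graphs with bounded principal ratio and $d=o(n)$, we have determined, up to a constant factor, how large the spectral gap must be to guarantee the limit $\mathbf M^\lambda$: the threshold is of order $d^{-1/3}$. Several cases lie outside our results. We have not treated dense graphs for which $n\gamma^3$ stays bounded, where we expect a bottleneck to remain visible in the limit. Nor have we treated graphs whose Perron vector is spread out but has an unbounded ratio. The hypercube and high-dimensional tori have gaps far below the threshold, so Theorem \ref{main} does not contain the results of \cite{BBN,BN}.

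For bounded degree, the constants in \eqref{constants} are expressed through moments of barely subcritical clusters. It would be interesting to know whether they converge whenever the graphs $\G_n$ converge locally.

\end{document}
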